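\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OM}{\mathbb{O}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\DC}{\mathcal{D}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\HB}{\mathbf{H}}
\newcommand{\un}{\underline}
\newcommand{\ot}{\otimes}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\END}{END}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}

\title{The Hecke category at a prime root of unity:\\ exceptional collections and the $d$-canonical basis}
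\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Elias and Qi that the $p$-dg Grothendieck group of the diagrammatic Hecke category of $S_n$ is the Hecke algebra at a root of unity, for every $n$ and every prime $p$. In fact, the Bott-Samelson bimodules of $n!$ explicit reduced words form a full exceptional collection in the compact derived category.

We also construct the predicted $d$-canonical basis, using the simple objects of an abelian category of Soergel bimodules with divided powers. Along the way we prove, for the Hecke category, a second conjecture of Elias and Qi: morphisms in the core of the $\mathfrak{sl}_2$ action are split.
\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

\subsection{The conjecture}

A $p$-dg category is a graded category over a field $\Bbbk$ of characteristic $p$, with a derivation $d$ of degree $2$ such that $d^p=0$. Khovanov \cite{Kho} observed that such structures are suited to categorification at a root of unity. The Grothendieck group of the compact derived category is a module over
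\[ \OM_p=\Z[v^{\pm1}]/(1+v^2+\cdots+v^{2p-2}). \]

Elias and Qi \cite{EQ} studied derivations of the diagrammatic Hecke category $\HC_n$ of $S_n$, defined over $\Bbbk[x_1,\ldots,x_n]$. Up to equivalence they found two nonzero \emph{good} differentials $d$ and $\bar d$, and they showed that these impose the Hecke relations on the Grothendieck group. Their main conjecture \cite[\S1.5]{EQ} is that this group is exactly the Hecke algebra over $\OM_p$. They announced the cases $n\le4$, based on a computation which was not written up. We prove the conjecture in general.

\subsection{The trouble with summands}

A compact object is only a direct summand of an iterated extension of representable modules, and summands can contribute new classes. The strategy in \cite{EQ} is to decompose every object explicitly and then appeal to positivity of the grading. For large $n$ the decompositions are unknown and positivity can fail. Worse, Qi \cite{Qi26} has recently found positively graded $p$-dg algebras whose Grothendieck groups contain extra torsion. His corrected criterion asks that the algebra vanish in degrees $0<i<2p-2$, which excludes $\HC_n$ for odd $p$.

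We will use neither positivity nor explicit idempotents. Instead we filter a Bott-Samelson bimodule by the position of the last strand. This is a coarse form of Soergel's support filtration \cite{Soe}. The point is that the twists of the differential separate. Those in the filtration involve only $x_n$, while those appearing in morphisms to its subquotients never involve $x_n$. As a result, all but one of the subquotients of a suitable reduced word are acyclic, and we can induct on $n$.

The use of semiorthogonal decompositions to compute $p$-dg Grothendieck groups is due to Qi and Sussan \cite{QS18}, who treated quasi-hereditary cellular algebras over a field. Twisted differentials on polynomial modules and on Bott-Samelson bimodules come from \cite{KQ,KR,QS22}, and our conventions for twists follow \cite{EQsl2}.

\subsection{The $d$-canonical basis}

Elias and Qi also suggested that Bott-Samelson bimodules should be filtered by one family of objects indexed by $S_n$, giving a new basis of the Hecke algebra. See \cite[\S1.7]{EQ}, and \cite[Conjecture 3.11]{EQsl2} for an $\mathfrak{sl}_2$ formulation. We construct such a family in characteristic $p$, using the divided powers of $d$. The main step is to show that a morphism killed by almost all divided powers is split. In characteristic zero this gives the conjecture on cores from \cite[\S1.3]{EQsl2}, in the case of $\HC_n$.

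\section{The answer}\label{sec:answer}

For $1\le k\le n$ let $c_k=s_{n-1}s_{n-2}\cdots s_k$, with $c_n=1$. Each $w\in S_n$ is uniquely $w'c_k$ with $w'\in S_{n-1}$. Its \emph{normal word} $\un w$ is the normal word of $w'$ followed by $(s_{n-1},\ldots,s_k)$, and is reduced. Define a total order recursively by
\[ u'c_k\prec w'c_j\quad\iff\quad k>j,\ \text{ or }\ k=j\text{ and }u'\prec w'. \]
Let $\HB$ be the Hecke algebra of $S_n$ over $\Z[v^{\pm1}]$, with standard basis $\delta_w$ and generators $b_i=\delta_{s_i}+v$. For a Bott-Samelson bimodule $X=B_{i_1}\cdots B_{i_m}$, put $b_X=b_{i_1}\cdots b_{i_m}$.

\begin{thm}\label{thm:main}
Let $\Bbbk$ be any field of characteristic $p>0$, and equip $\HC_n$ with the good differential $d$.
\begin{enumerate}
\item The unit $\Bbbk\to\END(B_{\un w})$ is a quasi-isomorphism, and $\HOM(B_{\un u},B_{\un w})$ is acyclic if $u\prec w$.
\item The grading shifts of the $B_{\un w}$ generate $\DC^c(\HC_n)$ as a triangulated category, without taking summands.
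\item There is an isomorphism of $\OM_p$-algebras $K_0(\DC^c(\HC_n))\cong\OM_p\ot_{\Z[v^{\pm1}]}\HB$ with $[B_i]\mapsto b_i$.
\end{enumerate}
\end{thm}

We use right modules. The relabeling $x_i\mapsto x_{n+1-i}$ exchanges $d$ and $\bar d$, and so does flipping diagrams upside-down. Hence (3) also holds for $\bar d$, and for left modules.

Call a homogeneous bimodule map $f$ \emph{split} if $fgf=f$ for some bimodule map $g$. Equivalently, $f$ is the direct sum of an isomorphism and a zero map.

\begin{thm}\label{thm:core}
Over any field, let $f$ be a homogeneous morphism in $\HC_n$ with $d^{(m)}(f)=0$ for all large $m$. Then $f$ is split.
\end{thm}

\begin{thm}\label{thm:basis}
In characteristic $p$ there is an abelian monoidal category $\AC_n$ of finite length, with the following properties. Its objects are Soergel bimodules with an action of the divided powers of $d$, they include all Bott-Samelson bimodules, and its short exact sequences split as bimodules.
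\begin{enumerate}
\item Each $B_{\un w}$ has a simple socle $L_w$. These are the simple objects of $\AC_n$ up to shift, without repetition.
\item The Bott-Samelson bimodule of any reduced word for $w$ contains $L_w$ once as a composition factor. Its other factors are shifts of $L_u$ with $u<w$ in the Bruhat order.
\item The characters ${}^db_w$ of the $L_w$ form a basis of $\HB$ with structure constants in $\Z_{\ge0}[v^{\pm1}]$. Each $L_w$ is compact, with class ${}^db_w$ in $K_0(\DC^c(\HC_n))$.
\item If $w$ is fully commutative, then $L_w=B_{\un w}$.
\end{enumerate}
\end{thm}

A composition series in $\AC_n$ splits as bimodules and is preserved by $d$. It is therefore a fantastic filtration in the sense of \cite[\S1.2]{EQ}, once the $L_w$ are adjoined as objects.

\begin{rem}
Here is what we do not claim. The $L_w$ are simple in $\AC_n$, but we do not rule out bimodule summands which are stable under $d$ alone. We work only with the standard realization. We also leave affine type $A$ open. There the non-acyclic spaces $\HOM(B_{i+1},B_i)\cong R\tw{2x_{i+1}}$ form a cycle, so the analog of Theorem \ref{thm:main}(1) is false.
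\end{rem}

\section{Preliminaries}

Until \S\ref{ssec:char0} the characteristic is $p>0$. We write $\HOM$ for the graded space of maps of all degrees.

\subsection{$p$-dg categories}

A $p$-complex is a graded module over $\Bbbk[d]/(d^p)$, and is acyclic when it is free. Let $\mathcal K$ be the stable category of finite-dimensional $p$-complexes. Idempotents split in $\mathcal K$, and $K_0(\mathcal K)=\OM_p$, where $v$ is the class of $\Bbbk$ in degree $1$.

For a $p$-dg category $\mathcal C$, put $h(X)=\HOM(-,X)$. We use the following facts about its derived category $\DC(\mathcal C)$, from \cite{Qi14}.
\begin{itemize}
\item Short exact sequences of $p$-dg modules give distinguished triangles, and idempotents split.
\item For $V\in\mathcal K$, maps $h(X)\ot V\to M$ in $\DC(\mathcal C)$ are the same as stable maps $V\to M(X)$.
\item $\DC^c(\mathcal C)$ is the smallest thick subcategory containing the grading shifts of all $h(X)$.
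\item Derived tensor products exist and are exact. In particular, a $p$-dg functor $F$ induces an exact functor with $h(X)\mapsto h(FX)$.
\end{itemize}
Applied to the monoidal product of $\HC_n$, the last fact makes $K_0(\DC^c(\HC_n))$ an algebra with $[X][Y]=[XY]$.

\subsection{Bimodules with divided powers}

Let $\Gamma$ be the divided power Hopf algebra, with basis $d^{(m)}$ in degree $2m$. It contains $\Bbbk[d]/(d^p)$. A module or bimodule is \emph{equivariant} if it carries a compatible graded $\Gamma$-action. Then $\Gamma$ acts on $\HOM$ spaces, and the invariant maps are those which commute with $\Gamma$.

Let $R=\Bbbk[x_1,\ldots,x_n]$ with $\deg x_i=2$ and $d(x_i)=x_i^2$. For $f=\sum a_ix_i$ with $a_i\in\Z$, let $R\tw f$, or simply $\tw f$, be the bimodule $R$ with generator $1_f$ in degree $\sum a_i$ and $d(1_f)=f1_f$. Divided powers are defined over $\Z$, since in one variable
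\[ d^{(m)}(x^\ell1_{ax})=\tbinom{\ell+a+m-1}{m}x^{\ell+m}1_{ax}. \]
The explicit maps in this section and the next are defined over $\Z$, between torsion-free modules. To check that they are invariant it is thus enough to check that they commute with $d$.

We write $\ot_R$ as juxtaposition, and $f^L,f^R$ for the two actions of $f\in R$. Let $R_w$ be $R$ with right action $m\cdot f=m\,w(f)$, so that $R_w\tw f\cong\tw{wf}R_w$. Set
\[ D_i=R\ot_{R^{s_i}}R,\qquad B_i=D_i\tw{-x_i},\qquad B_i^\vee=\tw{-x_{i+1}}D_i. \]
As bimodules, $B_i$ and $B_i^\vee$ are both the usual Soergel generator. A \emph{Bott-Samelson bimodule} is a product of $B_i$, with this equivariant structure. A \emph{Soergel bimodule} is a bimodule summand of a finite sum of shifts of these. An \emph{equivariant Soergel bimodule} is a Soergel bimodule with any equivariant structure. We have $R_{s_i}D_i\cong D_i$, and an equivariant exact sequence
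\begin{equation}\label{eq:basic}
0\to\tw{x_i+x_{i+1}}\to D_i\to R_{s_i}\to0,
\end{equation}
where the maps are $1\mapsto x_i\ot1-1\ot x_{i+1}$ and $f\ot g\mapsto f\,s_i(g)$.

\begin{lem}\label{lem:adj}
There is a natural isomorphism $\HOM(MB_i,M')\cong\HOM(M,M'B_i^\vee)$ of equivariant left $R$-modules.
\end{lem}

\begin{proof}
The left side is the space of $(R,R^{s_i})$-bimodule maps $M\to M'\tw{x_i}$. Let $z=x_i+x_{i+1}$. The Demazure operator $\partial_i$ is a Frobenius trace for $R^{s_i}\subset R$, and $\partial_i(dg)=d(\partial_ig)+z\partial_ig$. Hence $\partial_i\colon R\tw{-z}\to R^{s_i}$ is invariant, and the right adjoint of restriction to $R^{s_i}$ is $-\ot_{R^{s_i}}R\tw{-z}$. Finally $\tw{x_i}D_i\tw{-z}\cong B_i^\vee$, because $z\in R^{s_i}$.
\end{proof}

\subsection{Relation to the diagrammatic category}

We need two facts about Soergel bimodules, which go back to \cite{Soe,EK,EW}. In all characteristics they are proved in \cite[\S\S3--5]{Abe}. Abe's hypotheses hold here because, given two distinct transpositions, some $x_j$ is fixed by the first and moved by the second.
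\begin{itemize}
\item[(S1)] $\HC_n$ is monoidally equivalent to the category of Bott-Samelson bimodules and all bimodule maps. Soergel bimodules form a Krull-Schmidt category with split Grothendieck ring $\HB$, where $[X]=b_X$. Their $\HOM$ spaces are free left $R$-modules of finite rank.
\item[(S2)] Write $b_X=\sum_u h_u(X)\delta_u$. Then $\HOM(X,R_u)$ is a free left $R$-module of graded rank $v^{\ell(u)}h_u(X)$.
\end{itemize}
The class of a Soergel bimodule in $\HB$ is its \emph{character}. Throughout, $v$ raises degrees.

Our equivariant structures put a derivation on $\HC_n$. The two dots are invariant as maps $B_i\to\tw{-x_i}$ and $\tw{x_{i+1}}\to B_i$. So $d$ multiplies the enddot by $x_i$ and the startdot by $x_{i+1}$. By \cite[Theorem 2.1]{EQ}, a derivation is determined by its values on $R$ and on the dots. Ours is therefore the standard good differential of \cite{EQ}.

Call a short exact sequence of bimodules \emph{Hom-exact} if $\HOM(X,-)$ keeps it exact for every Soergel bimodule $X$. Call a finite filtration Hom-exact if each sequence $0\to M_{a-1}\to M_a\to M_a/M_{a-1}\to0$ is. Hom-exactness survives twisting. It survives tensoring on either side with a Soergel bimodule, since the $B_i$ are self-biadjoint as bimodules. It also survives refining a filtration by Hom-exact filtrations of its subquotients.

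\begin{lem}\label{lem:exact}
If $u<us_i$, then tensoring \eqref{eq:basic} on the left with $R_u$ gives a Hom-exact sequence.
\end{lem}

\begin{proof}
Apply $\HOM(X,-)$ for a Bott-Samelson bimodule $X$. By (S2) and adjunction, the three terms have graded ranks
\[ v^{\ell(u)+2}h_u(X),\qquad v^{\ell(u)+1}h_u(XB_i),\qquad v^{\ell(u)+1}h_{us_i}(X). \]
Since $h_u(XB_i)=vh_u(X)+h_{us_i}(X)$, the left exact sequence is exact by counting dimensions.
\end{proof}

\section{The last strand}

Put $y=x_n$ and $R'=\Bbbk[x_1,\ldots,x_{n-1}]$. We regard an $R'$-bimodule $T$ as the $R$-bimodule $T\ot\Bbbk[y]$ whenever it appears in a product of $R$-bimodules. It commutes with $\tw y$. Define
\[ C_k=B_{n-1}B_{n-2}\cdots B_k,\qquad N_k=\tw{(k-n)y}R_{c_k}, \]
so that $C_n=N_n=R$. Note that $c_k(k)=n$, that $c_k(j)=j$ for $j<k$, and that $c_k(j)=j-1$ for $j>k$.

Let $T$ and $T'$ be Soergel $R'$-bimodules. The operator $y^L-x_j^R$ kills $TN_k$ if $j=k$, and is injective on it otherwise. Consequently
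\begin{equation}\label{eq:NN}
\HOM(TN_k,T'N_j)=\begin{cases}\HOM(T,T')\ot\Bbbk[y]&j=k,\\0&j\ne k.\end{cases}
\end{equation}

\subsection{Two kinds of twists}

\begin{lem}\label{lem:table}
If $k\notin\{i,i+1\}$, then $N_kB_i\cong B_jN_k$ and $N_kB_i^\vee\cong B_j^\vee N_k$, where $j=c_k(i)\le n-2$. In the remaining cases there are equivariant Hom-exact sequences
\begin{subequations}
\begin{gather}
0\to\tw yN_{i+1}\to N_{i+1}B_i\to N_i\to0,\label{eq:up}\\
0\to N_{i+1}\to N_iB_i\to\tw{-y}N_i\to0,\label{eq:down}\\
0\to\tw{x_i}N_{i+1}\to N_{i+1}B_i^\vee\to N_i\to0,\label{eq:upv}\\
0\to N_{i+1}\to N_iB_i^\vee\to\tw{-x_i}N_i\to0.\label{eq:downv}
\end{gather}
\end{subequations}
\end{lem}

\begin{proof}
In the first case $c_k$ sends $(i,i+1)$ to $(j,j+1)$, which gives the isomorphisms. Next, $N_{i+1}R_{s_i}\cong\tw yN_i$. So Lemma \ref{lem:exact} gives a Hom-exact sequence
\[ 0\to\tw{x_i+y}N_{i+1}\to N_{i+1}D_i\to\tw yN_i\to0, \]
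and also $N_iD_i\cong\tw{-y}N_{i+1}D_i$. Twisting on the right by $-x_i$ has the effect of $-x_i$ on $N_{i+1}$ and of $-y$ on $N_i$. This yields \eqref{eq:up}, and a further left twist by $-y$ yields \eqref{eq:down}. The last two sequences follow from
\[ N_{i+1}B_i^\vee\cong\tw{-y}N_{i+1}D_i,\qquad N_iB_i^\vee\cong\tw{-x_i}N_iD_i\cong\tw{-x_i-y}N_{i+1}D_i.\qedhere \]
\end{proof}

The first two sequences twist only by $y$, and the last two never do. We use each observation in turn.

\begin{lem}\label{lem:flag}
\begin{enumerate}
\item Every Bott-Samelson bimodule has an equivariant Hom-exact filtration with subquotients $\tw{cy}TN_k$, where $c\in\Z$ and $T$ is a Bott-Samelson $R'$-bimodule.
\item For any equivariant Soergel $R'$-bimodule $T$, there is an equivariant Hom-exact filtration of $TC_k$ with top quotient $q\colon TC_k\to TN_k$, natural in $T$. Its other subquotients are $\tw yTB_{j-2}\cdots B_kN_j$ for $k<j\le n$.
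\end{enumerate}
\end{lem}

\begin{proof}
For (1), start from $R=N_n$. Multiply on the right by one $B_i$ at a time, and refine using Lemma \ref{lem:table}. For (2), put $M_j=TN_jB_{j-1}\cdots B_k$, so that $M_n=TC_k$ and $M_k=TN_k$. By \eqref{eq:up} there is a Hom-exact surjection $M_j\to M_{j-1}$ with kernel $\tw yTN_jB_{j-2}\cdots B_k$. The last factors commute with $N_j$.
\end{proof}

\subsection{The key acyclicity}

An equivariant left $R$-module is \emph{constant} if it is isomorphic to $U[y]=U\ot\Bbbk[y]$, for an equivariant $R'$-module $U$ which is free of finite rank.

\begin{prop}\label{prop:key}
Let $X$ be a Bott-Samelson bimodule and $T$ an equivariant Soergel $R'$-bimodule. Then $\HOM(X,TN_k)$ has a finite filtration with constant subquotients. In particular, $\HOM(X,\tw yTN_k)$ is acyclic.
\end{prop}

\begin{proof}
We induct on the length of $X$, for all $T$ and $k$ at once. The case $X=R$ is \eqref{eq:NN}. By Lemma \ref{lem:adj}, $\HOM(XB_i,TN_k)\cong\HOM(X,TN_kB_i^\vee)$. By Lemma \ref{lem:table}, $TN_kB_i^\vee$ has a Hom-exact filtration with subquotients $T'N_j$, where $T'$ is one of $T$, $T\tw{\pm x_i}$ or $TB_a^\vee$ with $a\le n-2$. Each $T'$ is an equivariant Soergel $R'$-bimodule, so induction applies.

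Twisting by $y$ turns $U[y]$ into a shift of $U\ot y\Bbbk[y]$. This is acyclic because $y\Bbbk[y]$ is, as $d(y^m)=my^{m+1}$.
\end{proof}

Any equivariant bimodule $M$ defines a $p$-dg module $h(M)=\HOM(-,M)$ over $\HC_n$. Combining Proposition \ref{prop:key} with Lemma \ref{lem:flag}(2), we obtain in $\DC(\HC_n)$
\begin{equation}\label{eq:qis}
h(\tw yTN_k)\cong0,\qquad h(q)\colon h(TC_k)\xrightarrow{\ \sim\ }h(TN_k).
\end{equation}

\section{Computing the Grothendieck group}

We now prove Theorem \ref{thm:main} by induction on $n$. For $n=0$ the category is $\Bbbk$ and there is nothing to prove.

\subsection{The collection is exceptional}

Let $T,T'$ be Bott-Samelson $R'$-bimodules and let $k\ge j$. The kernel of $q\colon TC_k\to TN_k$ has no maps to $T'N_j$, by Lemma \ref{lem:flag}(2) and \eqref{eq:NN}. So \eqref{eq:qis} gives a quasi-isomorphism
\[ \HOM(TC_k,T'C_j)\to\HOM(TC_k,T'N_j)=\HOM(TN_k,T'N_j). \]
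The target is zero for $k>j$, and is $\HOM(T,T')\ot\Bbbk[y]$ for $k=j$. The inclusion $\Bbbk\to\Bbbk[y]$ is a quasi-isomorphism, so the natural map
\[ \HOM(T,T')\to\HOM(TC_k,T'C_k) \]
is one too. Since $B_{\un w}=B_{\un{w'}}C_k$ for $w=w'c_k$, part (1) follows by induction.

\subsection{The collection is full}

Let $\TC\subset\DC(\HC_n)$ be the triangulated subcategory generated by the grading shifts of the $h(B_{\un w})$. It is closed under tensoring with finite-dimensional $p$-complexes. By induction, using the $p$-dg functor $T\mapsto TC_k$, it contains $h(TC_k)$ for every Bott-Samelson $R'$-bimodule $T$. By \eqref{eq:qis} it contains $h(\tw{cy}TN_k)$ for $c=0$ and $c=1$.

Let $V$ be the $p$-complex with basis $a$ and $b=d(a)$, in degrees $-1$ and $1$. There is an exact sequence of $p$-dg bimodules
\[ 0\to\tw{(c+1)y}\to\tw{cy}\ot V\to\tw{(c-1)y}\to0, \]
with maps $1\mapsto y\ot a+1\ot b$, and $1\ot a\mapsto1$, $1\ot b\mapsto-y$. It splits as bimodules, so it remains exact after applying $h(-\ot_RTN_k)$. Inducting up and down, $h(\tw{cy}TN_k)\in\TC$ for all $c\in\Z$. By Lemma \ref{lem:flag}(1), $\TC$ contains every representable module.

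It remains to deal with summands, for which we recall a standard fact. Suppose that $\mathcal X,\mathcal Y\subset\DC(\HC_n)$ are thick and $\Hom(\mathcal X,\mathcal Y)=0$. The category they generate consists of the objects $Z$ fitting into a triangle $X\to Z\to Y\to X[1]$, with $X\in\mathcal X$ and $Y\in\mathcal Y$. This triangle is functorial in $Z$, so the Grothendieck group is $K_0(\mathcal X)\oplus K_0(\mathcal Y)$. This category is also thick. Indeed, an idempotent of $Z$ lifts to an idempotent of $X$, which splits $X\to Z$ as a sum of maps $X_i\to Z_i$. Their cones are summands of $Y$, and so lie in $\mathcal Y$.

By part (1), the functor $\mathcal K\to\DC(\HC_n)$ given by $V\mapsto h(B_{\un w})\ot V$ is fully faithful. Its image $\TC_w$ is thick, since idempotents split in $\mathcal K$. Moreover $\Hom(\TC_u,\TC_w)=0$ for $u\prec w$. Applying the fact above repeatedly, $\TC$ is thick, so $\TC=\DC^c(\HC_n)$. This proves (2), and shows that
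\begin{equation}\label{eq:K0}
K_0(\DC^c(\HC_n))=\bigoplus_{w\in S_n}\OM_p\,[B_{\un w}].
\end{equation}

\subsection{The ring structure}

For $u\in S_n$, let $Z_u(X)$ be the linear dual of $\Bbbk\ot_R\HOM(X,R_u)$, with degrees raised by $\ell(u)$. The augmentation ideal of $R$ is stable under $d$, so $Z_u$ is a left $p$-dg module over $\HC_n$. By (S2), the graded dimension of $Z_u(X)$ is $\overline{h_u(X)}$, where the bar denotes the Kazhdan-Lusztig involution. The derived tensor product with $Z_u$ sends $h(X)$ to $Z_u(X)$, and hence sends $\DC^c(\HC_n)$ to $\mathcal K$. We obtain an $\OM_p$-linear map
\[ \ch\colon K_0(\DC^c(\HC_n))\to\OM_p\ot\HB,\qquad [M]\mapsto\sum_u\,[M\ot^{\mathbf L}Z_u]\;\overline{\delta_u}, \]
with $\ch[X]=\overline{b_X}=b_X$. It sends the basis \eqref{eq:K0} to a set which is unitriangular with respect to the standard basis, so it is bijective. It is multiplicative because $b_{XY}=b_Xb_Y$. This completes the proof of Theorem \ref{thm:main}. \qed

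\section{Which morphisms split?}

\subsection{Divided powers and constant modules}

Let $\Gamma_r\subset\Gamma$ be spanned by the $d^{(m)}$ with $m<p^r$. This is a local self-injective Hopf subalgebra, with socle in degree $2(p^r-1)$. Call a graded $\Gamma$-module \emph{negligible} if it is bounded below and free over every $\Gamma_r$. Extensions of negligible modules are negligible. Since $d^{(m)}(y)=y^{m+1}$, the module $y\Bbbk[y]$ is free over $\Gamma$. So $yE$ is negligible for every constant module $E$.

A vector is \emph{finite} if it generates a finite-dimensional $\Gamma$-module.

\begin{lem}\label{lem:neg}
A negligible module $F$ has no nonzero finite vectors. If $0\to F\to E\to E'\to0$ is exact, then $E^\Gamma\to(E')^\Gamma$ is bijective.
\end{lem}

\begin{proof}
In any fixed degree $F^{\Gamma_r}$ vanishes for large $r$. Thus $F$ has no invariants, and hence no finite-dimensional submodules. The sequence splits over each $\Gamma_r$. So for large $r$, a homogeneous invariant of $E'$ has a unique $\Gamma_r$-invariant lift. By uniqueness this lift is independent of $r$, and so is $\Gamma$-invariant.
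\end{proof}

\begin{lem}\label{lem:const}
Every finite $R$-linear map $U[y]\to U'[y]$ of constant modules has the form $f_0\ot1$. An extension of constant modules is constant.
\end{lem}

\begin{proof}
We have $\HOM_R(U[y],U'[y])=\HOM_{R'}(U,U')[y]$. As a $\Gamma$-module this is the sum of $\HOM_{R'}(U,U')$ and a negligible module, which proves the first claim.

Let $E$ be an extension of constant modules, and put $U=E/yE$. The surjection $\HOM_R(U[y],E)\to\HOM_{R'}(U,U)$ has kernel $y\HOM_R(U[y],E)$, an extension of negligible modules. So the identity lifts to an invariant map $U[y]\to E$. It is an isomorphism by Nakayama's lemma.
\end{proof}

\subsection{Layers}

For a bimodule $M$, let $M_{\ge k}$ be the kernel of $\prod_{j\ge k}(y^L-x_j^R)$, and put $\gr_kM=M_{\ge k}/M_{\ge k+1}$. Here $M_{\ge n+1}=0$. Symmetric polynomials act the same way on both sides of a Soergel bimodule $P$, so $P_{\ge1}=P$. The operator $y^L-x_k^R$ kills $\gr_kM$, so we can define an $R'$-bimodule
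\[ \rho_k(M)=(\gr_kM)N_k^{-1}\big/(y). \]
These functors are additive. They respect $\Gamma$-actions on objects and on morphisms, because $y$ and each $y^L-x_j^R$ generate $\Gamma$-stable ideals. By Lemma \ref{lem:flag}(2),
\[ (TC_k)_{\ge k}=TC_k,\qquad (TC_k)_{\ge k+1}=\ker q,\qquad \rho_k(TC_k)=T. \]

\begin{lem}\label{lem:layers}
Let $P$ be a Soergel bimodule.
\begin{enumerate}
\item $\rho_k(P)$ is a Soergel $R'$-bimodule, and $\gr_kP\cong\rho_k(P)N_k$ as bimodules.
\item Every map from a Soergel bimodule to $\gr_kP$ lifts to $P_{\ge k}$.
\item If $P$ is Bott-Samelson, then $\rho_k(P)$ has an equivariant filtration, split as bimodules, by shifts of Bott-Samelson $R'$-bimodules.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M$ have a filtration as in Lemma \ref{lem:flag}(1). We claim that (2) holds for $M$, and that $\gr_kM$ has an equivariant filtration, split as bimodules, by those subquotients which involve $N_k$.

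We induct on the length. Let $0\to A\to M\to E\to0$ be the last step, with $E=\tw{cy}TN_j$. By Hom-exactness $q$ lifts to a homogeneous bimodule map $\sigma\colon TC_j\to M$, whose image lies in $M_{\ge j}$. Now $E_{\ge k}$ is $E$ for $k\le j$, and is zero otherwise. Hence $(-)_{\ge k}$ and $\gr_k$ are exact on this sequence. As $\sigma(\ker q)\subset M_{\ge j+1}$, the map $\sigma$ induces a section $E\to\gr_jM$. A map from a Soergel bimodule to $E$ lifts through $q$, and then through $\sigma$ to $M_{\ge j}$. The claim follows.

This proves the lemma for Bott-Samelson bimodules, since the twist by $cy$ becomes a grading shift modulo $y$. Parts (1) and (2) pass to summands. For (1) we use that an indecomposable $T$ stays indecomposable over $R$, since reduction modulo $y$ has nilpotent kernel on degree zero endomorphisms.
\end{proof}

\subsection{The splitting theorem}

\begin{defn}
Let $\AC_0$ consist of the finite-dimensional graded $\Gamma$-modules. For $n\ge1$, let $\AC_n$ consist of the equivariant Soergel bimodules $P$ such that, for all $k$:
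\begin{itemize}
\item[(a)] $\HOM(P,TN_k)$ is constant for every equivariant Soergel $R'$-bimodule $T$;
\item[(b)] $\rho_k(P)\in\AC_{n-1}$.
\end{itemize}
The morphisms of $\AC_n$ are the invariant maps of degree zero.
\end{defn}

By Lemma \ref{lem:const} and induction, $\AC_n$ is closed under shifts and under equivariant extensions which split as bimodules. By Proposition \ref{prop:key}, Lemma \ref{lem:const} and Lemma \ref{lem:layers}(3), it contains the Bott-Samelson bimodules.

\begin{thm}\label{thm:split}
If $P,Q\in\AC_n$, then every finite homogeneous $f\in\HOM(P,Q)$ is split.
\end{thm}

\begin{proof}
We induct on $n$, the case $n=0$ being clear. After a shift, $f$ has degree zero. We use two standard facts about Krull-Schmidt categories. Every morphism is the direct sum of an isomorphism and a radical morphism, and a split radical morphism is zero.

Fix $k$ and put $\pi=\prod_{j\ne k}(y^L-x_j^R)$. For any Soergel bimodule $M$, multiplication by $\pi$ lands in $M_{\ge k}$, and gives a natural map $\pi_M\colon M\to\gr_kM$. Call $J$ a \emph{layer} if $J\cong TN_k$ for a Soergel $R'$-bimodule $T$. On a layer, $\pi$ is left multiplication by $\prod_{j<n}(y-x_j)$. We claim:
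\begin{itemize}
\item[$(*)$] If $J$ is a layer, $\phi\in\HOM(P,J)$, and either $\pi\phi$ or some $y^m\phi$ factors through $f$, then $\phi$ factors through $f$.
\end{itemize}
By additivity we may assume that $T$ is Bott-Samelson. Then $f^*\colon\HOM(Q,J)\to\HOM(P,J)$ is a finite map of constant modules. By Lemma \ref{lem:const} its cokernel is $U[y]$ for some $R'$-module $U$. Monic polynomials in $y$ act injectively on $U[y]$, which proves $(*)$.

\emph{Step 1: $g=\gr_kf$ is split.} Write $g$ as the sum of an isomorphism and a radical map of layers $g'\colon I\to J$. The map $\rho_k(f)$ is finite, so it is split by induction. Thus the reduction of $g'$ modulo $y$ is both split and radical, and hence is zero. Suppose that $g'\ne0$, and write $g'=y^m\gamma$ with $m\ge1$ and $\gamma\not\equiv0$ modulo $y$.

Let $e$ and $e'$ be the projections of $\gr_kP$ and $\gr_kQ$ onto $I$ and $J$. Then $y^m\gamma e\pi_P=e'\pi_Qf$. By $(*)$, we have $\gamma e\pi_P=\psi f$ for some $\psi\colon Q\to J$. Apply $\gr_k$ and restrict to $I$. This shows that $\pi\gamma$ factors through $g'$, so it vanishes modulo $y$. But modulo $y$, the element $\pi$ is $\pm x_1\cdots x_{n-1}$, which acts injectively on $J/yJ$. This is a contradiction, so $g'=0$.

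\emph{Step 2: $f$ is split.} Write $f$ as the sum of an isomorphism and a radical map $f'\colon P'\to Q'$. Both $(*)$ and Step 1 pass to the summand $f'$, for every $k$. Suppose that $f'\ne0$. Take $k$ maximal with $f'(P')\subset Q'_{\ge k}$, and let $\phi\colon P'\to\gr_kQ'$ be the induced nonzero map. With $g=\gr_kf'$ we have
\[ \pi\phi=g\pi_{P'}=\pi_{Q'}f'. \]
Choose $t$ with $gtg=g$. The first equality gives $\pi(gt\phi-\phi)=0$, so $gt\phi=\phi$. The second equality and $(*)$ give $\phi=\psi f'$ for some $\psi\colon Q'\to\gr_kQ'$. We can take $t$ and $\psi$ of degree zero. By Lemma \ref{lem:layers}(2), $t\psi$ lifts to a degree zero map $G\colon Q'\to P'_{\ge k}\subset P'$. Then
\[ \phi Gf'=gt\psi f'=gt\phi=\phi. \]
But $Gf'$ lies in the radical of a finite-dimensional algebra, so it is nilpotent. Hence $\phi=0$, a contradiction.
\end{proof}

\subsection{Implications in characteristic zero}\label{ssec:char0}

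\begin{proof}[Proof of Theorem \ref{thm:core}]
In characteristic $p$ this is Theorem \ref{thm:split}, so let $\Bbbk$ have characteristic zero. The double leaves basis \cite{EW} shows that the $\HOM$ spaces of $\HC_n$ are free over $\Z$ and commute with base change. So $f$ is defined over a finitely generated subring $A\subset\Bbbk$, where it is still killed by $d^{(m)}$ for large $m$.

Every maximal ideal of $A$ has finite residue field. The finite linear system $fgf=f$, with $g$ of degree $-\deg f$, is therefore solvable modulo every maximal ideal. If it were unsolvable over the fraction field of $A$, it would be unsolvable on a nonempty open subset of $\operatorname{Spec}A$. Such a subset contains a maximal ideal.
\end{proof}

In characteristic zero, the core of \cite{EQsl2} consists of the morphisms on which $d$ acts nilpotently. Since nonzero split maps are not radical, the core of each morphism space in $\HC_n$ meets the Jacobson radical trivially, as conjectured there.

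\section{The $d$-canonical basis}

We return to characteristic $p$ and prove Theorem \ref{thm:basis}.

\subsection{An abelian category}

\begin{prop}
The kernel, image and cokernel of a morphism in $\AC_n$ lie in $\AC_n$. Thus $\AC_n$ is abelian of finite length, its short exact sequences split as bimodules, and each $\rho_k$ is exact.
\end{prop}

\begin{proof}
By Theorem \ref{thm:split} the morphism $f$ is split. So the three bimodules are equivariant Soergel bimodules, and additive functors preserve the relevant exact sequences. Applying $\HOM(-,TN_k)$ to them gives the cokernel, image and kernel of $f^*$. These are constant, since $f^*=f_0\ot1$ by Lemma \ref{lem:const}. Condition (b) follows by induction on $n$. The length of an object is bounded by its rank over $R$.
\end{proof}

Let $\AC_{\ge k}$ be the Serre subcategory of objects with $P=P_{\ge k}$. By Lemma \ref{lem:layers}(1), the objects of $\AC_{\ge k}$ killed by $\rho_k$ are those of $\AC_{\ge k+1}$.

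\begin{prop}\label{prop:adjoint}
\begin{enumerate}
\item If $T\in\AC_{n-1}$, then $TC_k\in\AC_{\ge k}$. For $P\in\AC_{\ge k}$, the functor $\rho_k$ induces a bijection
\[ \Hom_{\AC_n}(P,TC_k)\to\Hom_{\AC_{n-1}}(\rho_kP,T). \]
\item Suppose that a class of objects of $\AC_n$ contains the shifts of Bott-Samelson bimodules, and has the two-out-of-three property for short exact sequences. Then it is all of $\AC_n$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (2) is clear for $n=0$, and we induct. The class of $T$ with $TC_k\in\AC_n$ satisfies the hypotheses of (2) for $n-1$, so it is all of $\AC_{n-1}$. Consider the maps
\[ \HOM(P,TC_k)\to\HOM(P,TN_k)=\HOM(\gr_kP,TN_k)\to\HOM(\rho_kP,T). \]
They are surjective by Lemmas \ref{lem:flag}(2) and \ref{lem:layers}(1). The first kernel is filtered by modules $\HOM(P,\tw yT'N_j)$, and the second is $y\HOM(P,TN_k)$. Both are negligible by (a). So Lemma \ref{lem:neg} proves (1).

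A class as in (2) contains every $TC_k$, by induction on $n$. For $P\in\AC_{\ge k}$, part (1) gives a map $P\to\rho_k(P)C_k$ which $\rho_k$ sends to the identity. Its kernel and cokernel lie in $\AC_{\ge k+1}$. By descending induction on $k$, the class contains $P$.
\end{proof}

Part (2) has two immediate consequences. Applying it in each variable in turn shows that $\AC_n$ is closed under tensor products. Also, $h(P)$ is compact for every $P\in\AC_n$, and $\ch[h(P)]$ is the specialization of the character of $P$.

\subsection{The simple objects}

Suppose that $T\in\AC_{n-1}$ has simple socle $T_0$. By Proposition \ref{prop:adjoint}(1), every nonzero subobject $L\subset TC_k$ has $\rho_kL\ne0$, and hence $\rho_kL\supset T_0$. So any two nonzero subobjects intersect, and $TC_k$ has a simple socle $L$. It is also the socle of $T_0C_k$, and $\rho_kL=T_0$.

Conversely, let $L$ be simple, and take $k$ maximal with $L\in\AC_{\ge k}$. A simple quotient $T_0$ of $\rho_kL$ gives an embedding $L\to T_0C_k$. So the simple objects of $\AC_n$ correspond bijectively to pairs $(k,T_0)$, with $T_0$ simple in $\AC_{n-1}$. The simple objects of $\AC_0$ are the shifts of $\Bbbk$. By induction we obtain Theorem \ref{thm:basis}(1), with $\rho_k(L_{w'c_k})=L_{w'}$.

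Let $m_u(P)$ be the multiplicity of $R_u$ in $P$ after tensoring with the fraction field of $R$. Lemma \ref{lem:layers}(1) gives $m_{w'c_k}(P)=m_{w'}(\rho_kP)$, so $m_w(L_w)\ne0$ by induction. If $X$ comes from a reduced word for $w$, then $m_w(X)=1$, and $m_u(X)=0$ unless $u\le w$. Thus every composition factor of $X$ is a shift of some $L_u$ with $u\le w$.

Exactly one factor has $m_w\ne0$. Since $L_u\subset B_{\un u}$, this factor has $u=w$. Comparing coefficients of $\delta_w$ in the characters of $X$ and $B_{\un w}$ shows that it is unshifted. This proves (2). The ${}^db_w$ are therefore unitriangular with respect to the standard basis. Their structure constants count the composition factors of $L_uL_w$, which proves (3).

\subsection{The example with $n=8$, revisited}

Define a contravariant functor $\tau$ on equivariant Soergel bimodules in three steps. Take the dual as a right $R$-module, exchange the left and right actions, and relabel by $x_i\mapsto x_{n+1-i}$. The first step sends $B_i$ to $B_i^\vee$, by Lemma \ref{lem:adj}, and the first two steps each reverse products. Hence
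\[ \tau(B_{i_1}\cdots B_{i_m})\cong B_{n-i_1}\cdots B_{n-i_m}. \]
By Proposition \ref{prop:adjoint}(2), $\tau$ restricts to an anti-autoequivalence of $\AC_n$. It satisfies $m_{w_0uw_0}(\tau P)=m_u(P)$.

Let $w$ be fully commutative, so that $w^*=w_0ww_0$ is too. For $|i-j|>1$ there is an invariant isomorphism $B_iB_j\cong B_jB_i$, so $\tau B_{\un w}\cong B_{\un{w^*}}$. It follows that $B_{\un w}$ has a simple head, on which $m_w$ is nonzero. The same is true of its socle, while $m_w(B_{\un w})=1$. So the socle maps onto the head, and $B_{\un w}$ is simple. This completes the proof of Theorem \ref{thm:basis}. \qed

\medskip
Finally, consider the word
\[ (s_3,s_2,s_1,s_5,s_4,s_3,s_2,s_6,s_5,s_4,s_3,s_7,s_6,s_5) \]
from \cite[\S1.7]{EQ}. It is the normal word of a fully commutative element $w\in S_8$, so its Bott-Samelson bimodule is $L_w$. For odd $p$, it is shown there that this bimodule is the sum of two indecomposables, with Kazhdan-Lusztig characters $b_w$ and $b_z$, where $z=s_2s_3s_2s_5s_6s_5$. Hence
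\[ {}^db_w=b_w+b_z, \]
as Elias and Qi predicted from a direct computation. For every odd $p$ and $n\ge8$, the $d$-canonical basis differs from both the Kazhdan-Lusztig basis and the $p$-canonical basis.

\begin{thebibliography}{EQ21}
\bibitem[Abe]{Abe} N.~Abe. A bimodule description of the Hecke category. \emph{Compos. Math.} 157, 2021. arXiv:1901.02336.
\bibitem[EK]{EK} B.~Elias and M.~Khovanov. Diagrammatics for Soergel categories. \emph{Int. J. Math. Math. Sci.}, Art. ID 978635, 2010.
\bibitem[EQ20]{EQ} B.~Elias and Y.~Qi. Categorifying Hecke algebras at prime roots of unity, part I. arXiv:2005.03128.
\bibitem[EQ21]{EQsl2} B.~Elias and Y.~Qi. Actions of $\mathfrak{sl}_2$ on algebras appearing in categorification. arXiv:2103.00048.
\bibitem[EW]{EW} B.~Elias and G.~Williamson. Soergel calculus. \emph{Represent. Theory} 20:295--374, 2016.
\bibitem[Kho]{Kho} M.~Khovanov. Hopfological algebra and categorification at a root of unity: the first steps. \emph{J. Knot Theory Ramifications} 25(3):1640006, 2016.
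\bibitem[KQ]{KQ} M.~Khovanov and Y.~Qi. An approach to categorification of some small quantum groups. \emph{Quantum Topol.} 6(2):185--311, 2015.
\bibitem[KR]{KR} M.~Khovanov and L.~Rozansky. Positive half of the Witt algebra acts on triply graded link homology. \emph{Quantum Topol.} 7(4):737--795, 2016.
\bibitem[Qi14]{Qi14} Y.~Qi. Hopfological algebra. \emph{Compos. Math.} 150(1):1--45, 2014.
\bibitem[Qi26]{Qi26} Y.~Qi. Stable cellularity in hopfological algebra. arXiv:2609.28295.
\bibitem[QS18]{QS18} Y.~Qi and J.~Sussan. $p$-DG cyclotomic nilHecke algebras II. arXiv:1811.04372.
\bibitem[QS22]{QS22} Y.~Qi and J.~Sussan. On some $p$-differential graded link homologies. \emph{Forum Math. Pi} 10, 2022.
\bibitem[Soe]{Soe} W.~Soergel. Kazhdan-Lusztig-Polynome und unzerlegbare Bimoduln \"uber Polynomringen. \emph{J. Inst. Math. Jussieu} 6(3):501--525, 2007.
\end{thebibliography}

\end{document}
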